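\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\EE}{{\bf E}}
\newcommand{\GE}{\mathsf{E}}
\newcommand{\LL}{{\cal L}}
\newcommand{\vv}{\overline{v^2}}

\begin{document}
\title{The localization length of the Anderson model\\ on thick wires at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Anderson model on a wire whose cross-section grows while the disorder tends to zero. We prove the Thouless relation between the localization length and the Drude conductivity, with its exact constant, and we show that the smallest Lyapunov exponents are asymptotically in the ratio $1:2:3:\cdots$. On a strip, the width may grow like a small inverse power of the coupling constant.
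\end{abstract}

\section{Introduction}

Thouless \cite{T} predicted that the localization length of a disordered wire is the length at which its Drude conductance drops to order one. The constant in this relation, and the equal spacing of the small Lyapunov exponents, were obtained in the physics literature from the sigma model and from the DMPK equation \cite{EL,Do,MPK}; see the review \cite{Be}. We derive both for the Anderson model
\[
H:=\triangle+\lambda V\quad\mbox{on }\ \ell^2({\bf Z}\times\Lambda),\qquad
\Lambda:=\prod_{i=1}^{d-1}\{1,\dots,\ell_i\},\quad W:=|\Lambda| .
\]
Here $d\ge2$, $\lambda>0$, $\triangle$ is the adjacency operator, and the $V(n,x)$ are bounded i.i.d.\ random variables with mean $0$ and variance $1$. Their law is fixed and may be singular. With $\triangle_\Lambda$ the adjacency matrix of $\Lambda$ and $V_n:={\rm diag}\,V(n,\cdot)$, the transfer matrices at energy $E$ are
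\[
T_n:=\begin{pmatrix}E-\triangle_\Lambda-\lambda V_n&-1\\1&0\end{pmatrix}.
\]
We number their non-negative Lyapunov exponents from below: $\gamma_1\le\dots\le\gamma_W$. The spectrum of $H$ is pure point and its eigenfunctions decay at least at the rate $\gamma_1>0$ \cite{KLS,MS}. The localization length is $1/\gamma_1$.

To state the prediction, let $e(q):=2\sum_i\cos q_i$ for $q\in[0,\pi]^{d-1}$. On the set ${\cal O}:=\{q:|E-e(q)|<2\}$ let $v(q):=\sqrt{4-(E-e(q))^2}$, and put
\[
n(E):=\frac1{\pi^d}\int_{\cal O}\frac{dq}{v(q)},\qquad
\vv(E):=\int_{\cal O}v(q)\,dq\Big/\int_{\cal O}\frac{dq}{v(q)} .
\]
These are the free density of states of ${\bf Z}^d$ and the Fermi surface average of the squared velocity along the wire. The golden rule gives the diffusion constant ${\sf D}=\vv(E)/(2\pi\lambda^2n(E))$, and the predicted localization length is $2\pi n(E){\sf D}W=\vv(E)W/\lambda^2$.

Let $\delta_\Lambda$ be the smallest distance between two eigenvalues of $\triangle_\Lambda$, counted with multiplicity.

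\begin{theorem}\label{Thouless}
There is a constant $C_0=C_0(d)$ with the following property. Along any sequence of pairs $(\Lambda,\lambda)$ with $\min_i\ell_i\to\infty$ and $0<\lambda\le(\delta_\Lambda/W)^{C_0}$, and for each fixed $j\ge1$,
\begin{equation}
\frac{W}{\lambda^2}\,\gamma_j(E)\ \longrightarrow\ \frac{j}{\vv(E)}
\label{limit}
\end{equation}
in Lebesgue measure on $E\in(-2d,2d)$.
\end{theorem}

\begin{remark}
For the strip, $d=2$, we have $\delta_\Lambda\ge cW^{-2}$, so (\ref{limit}) holds for $\lambda\le W^{-C}$ with an absolute constant $C$. For $d\ge3$ we have $\delta_\Lambda>0$ if, for instance, the $\ell_i+1$ are distinct primes $\ge7$ (Appendix II). The relation is expected to hold for much thicker wires too. We prove nothing about those.
\end{remark}

\begin{remark}
The closest earlier result is due to Schulz-Baldes \cite{SB}. For a strip with periodic boundary conditions he expressed $\gamma_1$, to order $\lambda^2$, through certain unknown channel weights, and deduced $\gamma_1\ge c\lambda^2/W$ for small $\lambda$. Equal spacing was derived in \cite{RS} under a random phase hypothesis. Weak disorder limits at fixed $W$ are studied in \cite{SS,BD,VV,SV}, and the DMPK equation is derived in \cite{BBD} for a modified model in which all channels have the same velocity. For models whose blocks are mean-field random matrices, the order of magnitude of the localization length is now known \cite{YY,Dr1,Dr2}. As far as we know, the constant in (\ref{limit}) had not been proved for the Anderson model, even when $\lambda\to0$ is taken first.
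\end{remark}

Theorem \ref{Thouless} follows from a statement at fixed energy. The eigenvalues of $\triangle_\Lambda$ are $e_k:=e(q_k)$, $k\in\Lambda$, where $q_k:=(\pi k_i/(\ell_i+1))_i$. We call the channel $k$ open if $|E-e_k|<2$, and then write
\[
E-e_k=2\cos\kappa_k,\quad 0<\kappa_k<\pi,\qquad v_k:=2\sin\kappa_k,\qquad h_k:=1/v_k .
\]
Let $p$ be the number of open channels and let $n_\Lambda(E):=(\pi W)^{-1}\sum_{k\,{\rm open}}h_k$ be the free density of states of the wire. Let $\omega=\omega(\Lambda,E)$ be the smallest of the numbers
\[
1,\qquad \big||E-e_k|-2\big|\quad(k\in\Lambda),\qquad
|1-e^{im\cdot\kappa}|\quad(m\in{\bf Z}^p,\ 0<|m|_1\le4).
\]

\begin{theorem}\label{main}
Fix $E$ with $0<n(E)<\infty$. Consider a sequence of pairs $(\Lambda,\lambda)$ with $\lambda>0$, $\omega>0$ and
\[
\min_i\ell_i\to\infty,\qquad n_\Lambda(E)\to n(E),\qquad \lambda W^5\omega^{-7}\to0 .
\]
Then (\ref{limit}) holds at $E$ for each fixed $j\ge1$.
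\end{theorem}

The plan of the proof comes from the work of Kotani and Nakano \cite{KN} on one-dimensional decaying potentials, which builds on \cite{AD}. They remove the oscillating terms from the equation of the Pr\"ufer phase by partial integration and arrive at a Riccati equation with a martingale term. They then compare it with a stationary Riccati equation that forgets its initial condition.

On a wire, the Pr\"ufer phase $e^{2i\theta}$ becomes a symmetric unitary $p\times p$ matrix $R$. Once the oscillating terms are removed, the numbers $r_{kl}=|R_{kl}|^2$ obey, in a weak sense and in the time $s=\lambda^2n$,
\[
\frac{dr_{kl}}{ds}\approx\frac{\phi_k\phi_l}{W}-2S(h_k+h_l)r_{kl},\qquad
\phi_k=h_k+\sum_lr_{kl}h_l,\quad S\approx\frac1W\sum_kh_k .
\]
This is the Riccati equation of radiative transfer, and its stationary form is the $H$-equation of Ambartsumian and Chandrasekhar \cite{Ch}. A comparison argument bounds $\phi$ from below by the minimal stationary solution $\phi^*$. Unitarity of $R$ forces $\phi$ and $\phi^*$ to have the same total mass, so the lower bound already gives $\phi\approx\phi^*$. We deduce that the slowest directions of the transfer matrix give the channel $k$ a weight proportional to $v_k\phi_k^*$. The exponents depend on these weights through a single moment of $\phi^*$, which can be computed exactly.

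\begin{remark}
The weights are not uniform. Uniform weights would replace $1/\vv(E)=\lim\sum h_k/\sum v_k$ by $\lim(p^{-1}\sum h_k)^2$, which is strictly larger by the Cauchy--Schwarz inequality. Thus the constant cannot be obtained by assuming isotropy.
\end{remark}

Section 2 introduces the matrix Pr\"ufer phase and removes the oscillating terms. The Riccati equation is derived in Section 3 and the comparison is carried out in Section 4. Section 5 treats the slow directions, and Section 6 completes the proofs. Closed channels and small divisors are dealt with in Sections 7 and 8. Up to the end of Section 6.1, and in Section 7, we work under the hypotheses of Theorem \ref{main} with $j$ fixed, discarding finitely many terms of the sequence when necessary. There the constants $c$, $C$ and those in $O(\cdot)$ depend only on $d$, $j$, $E$ and the law of $V$.

\section{Behavior of the matrix Pr\"ufer phase}

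\subsection{Notation}

Indices $k,l$ run over the open channels. Real functions of $k$ are identified with diagonal matrices, and $a,b$ always denote such functions. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Note that $1/2\le h_k\le\omega^{-1/2}$. Set
\[
N:=\prod_i(\ell_i+1),\qquad\langle K\rangle:=\frac1N\tr K,\qquad S:=\langle h\rangle .
\]
The normalized eigenvectors $\chi_k$ of $\triangle_\Lambda$ are products of sines, whence
\begin{equation}
c_{kl}:=N\sum_x\chi_k(x)^2\chi_l(x)^2
=\prod_i\Big(1+\tfrac12 1(l_i=k_i)+\tfrac12 1(l_i=\ell_i+1-k_i)\Big).
\label{c}
\end{equation}
Put $\sigma_{kl}:=c_{kl}h_kh_l/N$. For $M\ge1$ we split $h=h_\le+h_>$, where $h_>:=h\,1(h>M)$. Our small parameters are
\begin{gather*}
\tau:=\lambda\omega^{-2},\qquad\zeta:=\lambda W^4\omega^{-7},\qquad\eta(M):=\langle h_>\rangle,\\
\epsilon:=N\zeta+\frac1N\max_k\Big(h_k+\sum_l(c_{kl}-1)h_l\Big).
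\end{gather*}

\begin{lemma}\label{parameters}
We have $S\to\pi n(E)$, $\langle v\rangle/S\to\vv(E)$, $\epsilon\to0$, and
$\lim_{M\to\infty}\limsup\eta(M)=0$.
\end{lemma}

\begin{proof}
The first claim is the hypothesis on $n_\Lambda$, since $W/N\to1$. The points $q_k$ equidistribute, and the functions $v1_{\cal O}$ and $\min(1/v,M)1_{\cal O}$ are bounded and a.e.\ continuous. This gives the second claim, and also
\[
\tfrac12\eta(2M)\le S-\langle\min(h,M)\rangle\to\pi^{1-d}\int_{\cal O}(1/v-M)_+\,dq ,
\]
which proves the last one. By (\ref{c}), $1\le c_{kl}\le2^{d-1}$ and $\sum_l(c_{kl}-1)\le N-W$. Hence
$\epsilon\le N\zeta+M(1+N-W)/N+2^d\eta(M)$ for every $M$, and $\epsilon\to0$.
\end{proof}

\subsection{Pr\"ufer variables}

In an open channel we describe two consecutive values of a solution by $z_k\in{\bf C}$:
\begin{equation}
\big(\psi_k(n),\psi_k(n-1)\big)=v_k^{-1/2}\big(z_k+\bar z_k,\ e^{-i\kappa_k}z_k+e^{i\kappa_k}\bar z_k\big).
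\label{z}
\end{equation}
The Wronskian becomes the symplectic form $2\,{\rm Im}\,z^*z'$ on the real vector space ${\bf C}^p$. The free transfer matrix becomes $D_\kappa$, where $D_\theta:={\rm diag}(e^{i\theta_k})$. The symplectic Lie algebra ${\mathfrak g}$ consists of the maps
\[
Z=(A,B):\ z\mapsto iAz+B\bar z,\qquad A=A^*,\quad B=B^T .
\]

Let ${\cal M}$ be the compact manifold of pairs $\Theta=(L,F)$, where $L\subset{\bf C}^p$ is Lagrangian and $F\subset L$ has real codimension $j$. There is a unique symmetric unitary matrix $R$ with $L=\{z:z=R\bar z\}$. This is the matrix Pr\"ufer phase.

A frame of $\Theta$ is a $p\times j$ matrix $t$ whose columns form a basis of the orthogonal complement of $F$ in $L$. The map $z\mapsto t^*z$ is real on $L$ and has kernel $F$. For a symplectic map $g$ we transport $t$ to the frame $t'$ of $g\Theta$ defined by $t'^*gz=t^*z$, $z\in L$. Let $\vol(g|L)$ be the factor by which $g$ expands volume on $L$. Then $w:=-\frac12\log\det t^*t$ satisfies
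\begin{equation}
w(t')-w(t)=\log\vol(g|L)-\log\vol(g|F).
\label{w}
\end{equation}
This does not depend on the frame, and we denote it by $w(g\Theta)-w(\Theta)$.

For $Z\in{\mathfrak g}$ let $Zf(\Theta):=\frac d{ds}f(e^{sZ}\Theta)|_{s=0}$, and similarly for functions of the frame. Differentiating $z=R\bar z$ and $t^T\bar z={\rm const}$, we find
\begin{equation}
ZR=iAR+iR\bar A+B-R\bar BR,\qquad Zt=(iA-R\bar B)t .
\label{fields}
\end{equation}
We call $f$ invariant if $f(D_\theta\Theta)=f(\Theta)$ for all $\theta$, and set
\[
\|f\|_*:=\sup\{|Z_1\cdots Z_rf(\Theta)|:\ \Theta\in{\cal M},\ 1\le r\le3,\ \|Z_i\|\le1\}.
\]
Let $u$ be a frame with $u^*u=1$, and put $\rho(a):=u^*au$. The invariant functions that we shall use are $w$ and
\[
f_{a,b}:=\langle aRbR^*\rangle=\frac1N\sum_{k,l}a_kb_l|R_{kl}|^2,\qquad
q_a:=\tr\rho(a)^2=\tr\big((t^*t)^{-1}t^*at\big)^2 .
\]
Applying (\ref{fields}) up to three times and evaluating at $t=u$ gives
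\begin{equation}
\|w\|_*\le C,\qquad\|f_{a,b}\|_*\le C\|a\|\|b\|,\qquad\|q_a\|_*\le C\|a\|^2 .
\label{norms}
\end{equation}

Let $(U_n)_{kl}:=\sqrt{h_kh_l}\sum_x\chi_k(x)\chi_l(x)V(n,x)$, so that $\EE(U_n)_{kl}^2=\sigma_{kl}$, and let $\Xi_n:=(U_n,iU_n)\in{\mathfrak g}$. The next proposition eliminates the closed channels. It is proved in Appendix I.

\begin{proposition}\label{reduction}
There are a non-random $Q\in{\mathfrak g}$ and a stationary process $(V_n,\Theta_n,Z_n)_{n\in{\bf Z}}$, with $\Theta_n\in{\cal M}$ and $Z_n\in{\mathfrak g}$, such that the following holds. The process is adapted to a filtration $({\cal F}_n)$, $V_n$ is independent of ${\cal F}_{n-1}$, and
\begin{gather*}
\Theta_n=D_\kappa e^{Z_n}\Theta_{n-1},\qquad Z_n=\lambda\Xi_n+O(\tau^2),\qquad
\EE[Z_n|{\cal F}_{n-1}]=\lambda^2Q+O(\tau^3),\\
\|\lambda\Xi_n\|\le C\tau,\qquad\|\lambda^2Q\|\le C\tau^2,\qquad
\EE[w(\Theta_1)-w(\Theta_0)]=\gamma_1+\dots+\gamma_j .
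\end{gather*}
\end{proposition}

We write $\nu(f):=\EE f(\Theta_0)$.

\subsection{Removal of the oscillating terms}

Let $\GE$ be the expectation over an auxiliary centered Gaussian element $Z=(A,B)$ of ${\mathfrak g}$. Its entries $A_{kl}$, $B_{kl}$ with $k\le l$ are independent, and $\GE|A_{kl}|^2=\GE|B_{kl}|^2=\sigma_{kl}$. The $A_{kk}$ are real, and all other entries are rotation invariant complex variables. Define $\LL f:=\frac12\GE[Z^2f]$.

\begin{proposition}\label{averaging}
Let $f$ be a smooth real invariant function on ${\cal M}$, or let $f=w$. There is a function $\hat f$ on ${\cal M}$, linear in $f$, such that $|\hat f|\le C\lambda\zeta\|f\|_*$ and $\tilde f:=f+\hat f$ satisfies
\begin{equation}
\tilde f(\Theta_n)-\tilde f(\Theta_{n-1})=\lambda^2\LL f(\Theta_{n-1})+Y_n(f)+O(\lambda^2\zeta\|f\|_*).
\label{Ito}
\end{equation}
The $Y_n(f)$ are martingale differences with
\begin{equation}
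\EE Y_n(f)^2\le C\lambda^2\big(\nu(\GE(Zf)^2)+\zeta\|f\|_*^2\big).
\label{variance}
\end{equation}
In particular, for $f$ defined on ${\cal M}$ and for $w$ respectively,
\begin{equation}
|\nu(\LL f)|\le C\zeta\|f\|_*,\qquad
\gamma_1+\dots+\gamma_j=\lambda^2\big(\nu(\LL w)+O(\zeta)\big).
\label{stationary}
\end{equation}
\end{proposition}

\begin{proof}
We begin with a summation by parts. Let $\Psi$ be a function on ${\cal M}$ with $|\Psi|\le K$ and $|Z\Psi|\le K\|Z\|$ for $Z\in{\mathfrak g}$. Suppose that
$\Psi(D_\theta\Theta)=\sum_{|m|_1\le4}e^{im\cdot\theta}\Psi_m(\Theta)$.
Each Fourier coefficient $\Psi_m$ obeys the same two bounds, so
$\Psi_m(\Theta_n)=e^{im\cdot\kappa}\Psi_m(\Theta_{n-1})+O(K\tau)$.
There are $O(W^4)$ frequencies. Hence $\Psi^\sharp:=\sum_{m\ne0}\Psi_m/(1-e^{im\cdot\kappa})$ satisfies $|\Psi^\sharp|\le CKW^4/\omega$ and
\begin{equation}
\Psi^\sharp(\Theta_n)-\Psi^\sharp(\Theta_{n-1})=(\Psi_0-\Psi)(\Theta_{n-1})+O(K\tau W^4/\omega).
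\label{parts}
\end{equation}

By invariance of $f$, Taylor's formula and Proposition \ref{reduction},
\[
\EE[f(\Theta_n)-f(\Theta_{n-1})|{\cal F}_{n-1}]=\Psi(\Theta_{n-1})+O(\tau^3\|f\|_*),\qquad
\Psi:=\lambda^2\big(Qf+\tfrac12\EE[\Xi_1^2f]\big).
\]
Replacing $\Theta$ by $D_\theta\Theta$ in $\Psi$ amounts to conjugating $Q$ and $\Xi_1$ by $D_\theta$. This multiplies $A_{kl}$ by $e^{-i(\theta_k-\theta_l)}$ and $B_{kl}$ by $e^{-i(\theta_k+\theta_l)}$. So $\Psi$ is of the above type, with $K=C\tau^2\|f\|_*$.

To find $\Psi_0$, take $\theta$ uniformly distributed. The elements $(A,0)$ with $A$ diagonal annihilate $f$, and the mean of the conjugated $Q$ is such an element. Next, split both the conjugated $\Xi_1$ and the Gaussian $Z$ into the diagonal of $A$ and the remainder. In both cases the two parts are uncorrelated, so only the remainder contributes. The two remainders have the same second moments. Therefore $\Psi_0=\lambda^2\LL f$. Since $\tau^3W^4/\omega=\lambda^2\zeta$, the choice $\hat f:=\Psi^\sharp$ gives (\ref{Ito}), with $Y_n(f)$ the increment of $\tilde f$ minus its conditional mean.

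This increment equals $\lambda\Xi_nf(\Theta_{n-1})+O(\lambda\zeta\|f\|_*)$. Apply (\ref{parts}) to $\Psi=\lambda^2\EE[(\Xi_1f)^2]$, for which $K=C\tau^2\|f\|_*^2$ and $\Psi_0=\lambda^2\GE(Zf)^2$. Taking expectations gives (\ref{variance}). Finally, (\ref{stationary}) is the expectation of (\ref{Ito}).
\end{proof}

\section{Riccati equation}

We write $X=O_h(r)$ if $\|h^{-1/2}Xh^{-1/2}\|\le Cr$. Such a matrix has trace norm at most $CrNS$, so $\langle XK\rangle=O(r\|K\|)$.

\begin{lemma}\label{moments}
For every $p\times p$ matrix $K$,
\begin{gather}
\GE[AKA],\ \GE[BK\bar B]=\langle hK\rangle h+O_h(\epsilon\|K\|),\qquad
\GE[AK\bar A]=O_h(\epsilon\|K\|),\label{mean}\\
\GE|\tr AK|^2+\GE|\tr BK|^2\le C\epsilon\|h^{1/2}K\|_2^2 .\label{var}
\end{gather}
The same holds with $(A,B)$ replaced by $(\bar A,\bar B)$. Moreover $\Sigma:=\GE[A^2]=\GE[B\bar B]$ is diagonal, and $\Sigma=Sh+O_h(\epsilon)$.
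\end{lemma}

\begin{proof}
The matrix $\GE[AKA]$ is diagonal, with entries
\[
\sum_l\sigma_{kl}K_{ll}=h_k\big(\langle hK\rangle+O(\epsilon\|K\|)\big).
\]
The matrix $X:=\GE[AK\bar A]$ has entries $\sigma_{kl}K_{lk}$, and $\GE[BK\bar B]$ is $\GE[AKA]$ plus the off-diagonal part of $X$. Now
\[
h^{-1/2}Xh^{-1/2}=\frac1Nh^{1/2}K^Th^{1/2}+\frac1N\Big((c_{kl}-1)\sqrt{h_kh_l}\,K_{lk}\Big)_{k,l}.
\]
Both terms have norm at most $\epsilon\|K\|$, the second by the Schur test with weights $\sqrt{h_k}$. This proves (\ref{mean}), and $K=1$ gives the claim on $\Sigma$. The left side of (\ref{var}) is at most $3\sum\sigma_{kl}|K_{kl}|^2$, and $\sigma_{kl}\le C\epsilon h_k$. Lastly, $(\bar A,\bar B)$ has the same law as $(A,B)$.
\end{proof}

The central quantity is the positive linear functional
\[
\mu(a)=\mu(a;\Theta):=\langle ha\rangle+f_{a,h}
=\frac1N\sum_ka_k\Big(h_k+\sum_l|R_{kl}|^2h_l\Big).
\]
The matrix $(|R_{kl}|^2)$ is doubly stochastic. Hence, for every set ${\cal C}$ of channels,
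\begin{equation}
\mu(1)=2S,\qquad
\mu(1_{\cal C})\le\frac2N\times\big(\mbox{the sum of the $|{\cal C}|$ largest $h_k$}\big).
\label{mass}
\end{equation}

\begin{proposition}\label{Riccati}
If $\|a\|,\|b\|\le1$, then
\[
\LL f_{a,b}=\mu(a)\mu(b)-2S(f_{ha,b}+f_{a,hb})+O(\epsilon),\qquad
\GE(Zf_{a,b})^2\le C\epsilon .
\]
\end{proposition}

\begin{proof}
By the product rule,
\[
\LL f_{a,b}=2\,{\rm Re}\,\langle a(\LL R)bR^*\rangle+\GE\langle a(ZR)b(ZR)^*\rangle .
\]
Products of an entry of $A$ with an entry of $B$ or $\bar B$ have mean zero, and so do products of two entries of $B$. Thus (\ref{fields}) gives $\LL R=-\Sigma R-R\Sigma-\GE[AR\bar A]$. By Lemma \ref{moments} the first term is $-2S(f_{ha,b}+f_{a,hb})+O(\epsilon)$.

In the second term, the four summands of $ZR$ contribute
\begin{align*}
\GE\langle aARbR^*A\rangle&=\langle ha\rangle f_{h,b}+O(\epsilon),&
\GE\langle aR\bar Ab\bar AR^*\rangle&=f_{a,h}\langle hb\rangle+O(\epsilon),\\
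\GE\langle aBb\bar B\rangle&=\langle ha\rangle\langle hb\rangle+O(\epsilon),&
\GE\langle aR\bar BRbR^*BR^*\rangle&=f_{a,h}f_{h,b}+O(\epsilon).
\end{align*}
The only cross term that survives is $2\,{\rm Re}\,\GE\langle aARb\bar AR^*\rangle=O(\epsilon)$. Since $R$ is symmetric we have $f_{h,b}=f_{b,h}$, so the total is $\mu(a)\mu(b)+O(\epsilon)$.

Finally, $Zf_{a,b}$ is a sum of boundedly many terms $\langle XK\rangle$ with $X\in\{A,\bar A,B,\bar B\}$ and $\|K\|\le1$. The second claim follows from (\ref{var}).
\end{proof}

We need the integrated form of this equation. For $s\ge0$ put
\[
a[s]:=e^{-2Shs}a,\qquad \mu_s(a):=\mu\big(a;\Theta_{-\lfloor s/\lambda^2\rfloor-1}\big).
\]
Since $h\ge1/2$, we have $\|a[s]\|\le e^{-Ss}\|a\|$.

\begin{lemma}\label{Duhamel}
For non-random $a,b$,
\[
\EE\Big|f_{a,b}(\Theta_0)-\int_0^\infty\mu_s(a[s])\,\mu_s(b[s])\,ds\Big|\le C\sqrt\epsilon\,\|a\|\|b\| .
\]
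\end{lemma}

\begin{proof}
Let $\|a\|=\|b\|=1$, $s_n:=\lambda^2n$ and $f^n:=f_{a[s_n],b[s_n]}$. We have the telescoping sum
\[
\tilde f^0(\Theta_0)=\sum_{n\ge0}\Big\{\tilde f^n(\Theta_{-n})-\tilde f^n(\Theta_{-n-1})+(\tilde f^n-\tilde f^{n+1})(\Theta_{-n-1})\Big\}.
\]
By (\ref{norms}), $\|f^n\|_*\le Ce^{-2Ss_n}$ and $\|f^n-f^{n+1}\|_*\le C\lambda^2\|h\|e^{-2Ss_n}$. Since $\lambda\|h\|\le\zeta$, Taylor's formula in $s$ and the linearity of $f\mapsto\hat f$ give
\[
\tilde f^n-\tilde f^{n+1}=2S\lambda^2\big(f_{ha[s_n],b[s_n]}+f_{a[s_n],hb[s_n]}\big)+O(\lambda^2\zeta e^{-2Ss_n}).
\]
By (\ref{Ito}) and Proposition \ref{Riccati}, the $n$-th term of the sum is therefore
\[
\lambda^2\mu_{s_n}(a[s_n])\,\mu_{s_n}(b[s_n])+Y_{-n}(f^n)+O(\lambda^2\epsilon e^{-2Ss_n}).
\]
Within the same error, the first summand equals the integral in the statement taken over $[s_n,s_{n+1})$. The errors add up to $O(\epsilon)$, and $\hat f^0=O(\epsilon)$. The $Y_{-n}(f^n)$ are orthogonal, and their variances add up to $O(\epsilon)$ by (\ref{variance}) and Proposition \ref{Riccati}.
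\end{proof}

\section{A comparison argument}

We compare $\mu$ with the non-random positive functionals defined by
\begin{equation}
\mu^{(0)}:=0,\qquad
\mu^{(i+1)}(a):=\langle ha\rangle+\int_0^\infty\mu^{(i)}(a[s])\,\mu^{(i)}(h[s])\,ds .
\label{iteration}
\end{equation}
The next lemma is a discrete version of classical facts about the $H$-equation for conservative scattering \cite{Ch}. What matters here is that the rate of convergence does not depend on $\Lambda$.

\begin{lemma}\label{H}
The $\mu^{(i)}$ increase to a functional $\mu^*$ which satisfies (\ref{mass}). We have $\mu^{(i)}(1)=2S\beta_i$, where $\beta_i\uparrow1$ is a universal sequence. Moreover
\begin{equation}
\int_0^\infty\mu^*(1[s])\,\mu^*(b[s])\,ds=\langle b\rangle,\qquad
\mu^*(v)^2=4S\langle v\rangle .
\label{identities}
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity follows by induction. Since $\frac d{ds}1[s]=-2Sh[s]$, we have
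$\mu^{(i+1)}(1)=S+\mu^{(i)}(1)^2/(4S)$. Thus $\beta_0=0$ and $\beta_{i+1}=(1+\beta_i^2)/2$, so $\beta_i\uparrow1$. The limit $\mu^*(a)=\sum_k\mu^*_ka_k$ exists, has mass $2S$, and is a fixed point of (\ref{iteration}). In components,
\begin{equation}
N\mu^*_k=h_k+\sum_lr_{kl}h_l,\qquad\mbox{where}\quad
r_{kl}:=\frac{N\mu^*_k\mu^*_l}{2S(h_k+h_l)} .
\label{fixed}
\end{equation}
On the other hand $\sum_lr_{kl}(h_k+h_l)=N\mu_k^*$, because $\mu^*(1)=2S$. Subtracting, we get $\sum_lr_{kl}=1$. So $r$ is doubly stochastic, which gives (\ref{mass}) for $\mu^*$. It also gives the first identity, whose left side is $N^{-1}\sum r_{kl}b_l$. For the second, $(v_k+v_l)/(h_k+h_l)=v_kv_l$ yields
\[
2N\langle v\rangle=\sum_{k,l}r_{kl}(v_k+v_l)=\frac N{2S}\,\mu^*(v)^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{comparison}
$\displaystyle\alpha:=\sup_{\|a\|\le1}\nu\big(|\mu(a)-\mu^*(a)|^2\big)^{1/2}\to0$.
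\end{proposition}

\begin{proof}
Let $\alpha_i:=\sup_{0\le a\le1}\nu\big((\mu^{(i)}(a)-\mu(a))_+\big)$, so that $\alpha_0=0$. Fix $0\le a\le1$ and $M\ge1$. By positivity, $\mu(a)\ge\langle ha\rangle+f_{a,h_\le}$. By $\mu^{(i)}\le\mu^*$ and (\ref{identities}) with $b=h_>$,
\[
\mu^{(i+1)}(a)\le\langle ha\rangle+\int_0^\infty\mu^{(i)}(a[s])\,\mu^{(i)}(h_\le[s])\,ds+\eta(M).
\]
For non-negative numbers, $x'y'-xy\le(x'-x)_+y'+x(y'-y)_+$. All our functionals have mass at most $2S$, so stationarity gives
\[
\EE\Big(\mu^{(i)}(a[s])\,\mu^{(i)}(h_\le[s])-\mu_s(a[s])\,\mu_s(h_\le[s])\Big)_+\le4SMe^{-2Ss}\alpha_i .
\]
Together with Lemma \ref{Duhamel} this shows
\[
\alpha_{i+1}\le2M\alpha_i+CM\sqrt\epsilon+\eta(M).
\]
Take the limit along the sequence and then let $M\to\infty$. By Lemma \ref{parameters} and induction, $\alpha_i\to0$ for each $i$.

For $0\le a\le1$ and every $i$ we have
$\nu\big((\mu^*(a)-\mu(a))_+\big)\le\alpha_i+2S(1-\beta_i)$.
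So the left side tends to $0$ uniformly in $a$. Since $\mu(1)=\mu^*(1)$, replacing $a$ by $1-a$ controls the negative part. To conclude, use $|\mu(a)-\mu^*(a)|\le2S$ and write a general $a$ as $a_+-a_-$.
\end{proof}

\section{Analysis of the slow directions}

\subsection{The equation for the frame}

Put $\Pi:=uu^*$ and $y:=\tr\rho(h)\ge1/2$. We shall often use
\begin{equation}
\tr[\rho(a)\rho(b)]=\sum_{k,l}a_kb_l|\Pi_{kl}|^2,\qquad(\tr\rho(a))^2\le jq_a .
\label{positive}
\end{equation}
For $j=1$, formula (\ref{Lw}) below is the counterpart of the formula of Schulz-Baldes \cite{SB}.

\begin{lemma}\label{frame}
We have
\begin{equation}
2\LL w=\sum_{k,l}\sigma_{kl}\Pi_{kk}\Pi_{ll}+\sum_{k\ne l}\sigma_{kl}|\Pi_{kl}|^2 .
\label{Lw}
\end{equation}
For every non-random $a$,
\begin{equation}
\nu\Big(\tr\big[\rho(a)\big(2S\rho(ha)-\mu(a)\rho(h)\big)\big]\Big)
=O\Big(\epsilon\|a\|\,\nu\big(y\tr\rho(|a|)\big)+\zeta\|a\|^2\Big).
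\label{balance}
\end{equation}
\end{lemma}

\begin{proof}
Let $I_a:=t^*at$. By (\ref{fields}), $\LL t=-\Sigma t$, and hence
\[
\LL I_a=t^*\big(-2\Sigma a+\GE[AaA]+\GE[BR^*aR\bar B]\big)t .
\]
In particular $\LL I_1=0$. From now on we evaluate at $t=u$. Then (\ref{mean}) gives
\[
\LL I_a=\mu(a)\rho(h)-2S\rho(ha)+O(\epsilon\|a\|y).
\]
The matrix $ZI_a$ is $u^*a(iA-R\bar B)u$ plus its adjoint. Apply (\ref{var}) to each entry, with $K=u'u''^*a$ or $K=u'u''^*aR$, where $u',u''$ are columns of $u$. This gives
\[
\GE\|ZI_a\|_2^2\le C\epsilon\,y\tr\rho(a^2).
\]
The chain rule for $q_a=\tr(I_1^{-1}I_a)^2$ at $I_1=1$ now yields
\begin{align*}
\LL q_a&=2\tr[\rho(a)\LL I_a]+O\big(\GE\|ZI_a\|_2^2+\|\rho(a)\|^2\,\GE\|ZI_1\|_2^2\big)\\
&=2\tr\big[\rho(a)\big(\mu(a)\rho(h)-2S\rho(ha)\big)\big]+O\big(\epsilon\|a\|\,y\tr\rho(|a|)\big).
\end{align*}
Then (\ref{balance}) follows from (\ref{stationary}) and (\ref{norms}).

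The columns of $u$ lie in $L$, so $u^*R=u^T$ and $ZI_1=-(X+X^*)$ with $X:=u^T\bar Bu$. Therefore
\[
\LL w=-\tfrac12\tr\LL I_1+\tfrac14\GE\tr(ZI_1)^2=\tfrac12\GE\|X\|_2^2
=\tfrac12\tr\big(\Pi\,\GE[B\bar\Pi\bar B]\big).
\]
The exact formula for $\GE[BK\bar B]$ in the proof of Lemma \ref{moments} turns this into (\ref{Lw}).
\end{proof}

\subsection{Small sets of channels}

The $h_k$ are not uniformly bounded, so we first show that the channels near a threshold are negligible.

\begin{lemma}\label{tail}
We have $\nu(y^2)\le C$, and $\nu(q_{h_>})\le C(\eta(M)+\epsilon)$ for all $M\ge1$.
\end{lemma}

\begin{proof}
Write $b:=h_>$ and $a^r:=1(b>r)$ for $0<r<\|h\|$, so that $\int a^r\,dr=b$. By (\ref{positive}) and symmetry,
\[
\int\tr[\rho(a^r)\rho(ha^r)]\,dr=\sum_{k,l}\min(b_k,b_l)\frac{b_k+b_l}2|\Pi_{kl}|^2\ge\frac12q_b .
\]
By (\ref{mass}), $\mu(a^r)\le\mu(1(h>M))\le2\eta(M)$. Also $\tr[\rho(b)\rho(h)]\le y^2$, $\tr\rho(b)\le y$ and $\zeta\|h\|\le\zeta N\le\epsilon$. Integrating (\ref{balance}) for $a=a^r$ over $r$, we obtain
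\[
\nu(q_b)\le C(\eta(M)+\epsilon)\,\nu(y^2).
\]
On the other hand $y^2\le2j^2M^2+2jq_b$. For one sufficiently large fixed $M$, Lemma \ref{parameters} thus gives $\nu(y^2)\le2j^2M^2+\frac12\nu(y^2)$ from some term of the sequence on. Both claims follow.
\end{proof}

\begin{lemma}\label{reduced}
$\nu\big(|2N\LL w-y^2-q_h|\big)\to0$.
\end{lemma}

\begin{proof}
For each $i\le d-1$, partition the open channels into classes according to the set $\{k_i,\ell_i+1-k_i\}$. Below, ${\cal C}$ runs over the classes of all $d-1$ partitions. By (\ref{c}), $c_{kl}=1$ and $k\ne l$ unless $k,l$ lie in a common class. Using (\ref{Lw}), $|\Pi_{kl}|^2\le\Pi_{kk}\Pi_{ll}$ and (\ref{positive}), we get
\begin{equation}
|2N\LL w-y^2-q_h|\le C\sum_{\cal C}\big(\tr\rho(h1_{\cal C})\big)^2
\le CM^2\sum_{\cal C}q_{1_{\cal C}}+Cq_{h_>} .
\label{classes}
\end{equation}
Each class has at most $2W/\min_i\ell_i$ elements. So (\ref{mass}) gives
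\[
\mu(1_{\cal C})\le\epsilon':=\inf_{M'\ge1}\Big(\frac{4M'}{\min_i\ell_i}+2\eta(M')\Big),
\]
and $\epsilon'\to0$. Sum (\ref{balance}) over $a=1_{\cal C}$. Since $h\ge1/2$ and $\sum_{\cal C}1_{\cal C}=d-1$,
\[
S\sum_{\cal C}\nu(q_{1_{\cal C}})\le C(\epsilon'+\epsilon)\nu(y)+CW\zeta\to0 .
\]
Insert this and Lemma \ref{tail} into (\ref{classes}), and let $M\to\infty$ last.
\end{proof}

\subsection{The limiting weights}

Define the probability $\varpi(a):=\mu^*(va)/\mu^*(v)$ on the open channels. By (\ref{identities}),
\begin{equation}
y_*:=\varpi(h)=\frac{2S}{\mu^*(v)}=\sqrt{\frac S{\langle v\rangle}} .
\label{ystar}
\end{equation}

\begin{proposition}\label{weights}
$\nu\big(\|\rho(h)-y_*1\|_2^2\big)\to0$.
\end{proposition}

\begin{proof}
Let ${\cal G}a:=\mu^*(a)h-2Sha$. This generates the Markov chain that jumps from $k$ to $l$ at the rate $h_k\mu^*_l$, and $\varpi$ is invariant for it. Since $h_k\mu_l^*\ge\frac12\mu_l^*$, the chain is resampled from a fixed law at rate $S$, whatever its state. Hence, if $\varpi(a)=0$,
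\[
\|e^{s{\cal G}}a\|\le2e^{-Ss}\|a\| .
\]
Replace $\mu$ by $\mu^*$ in (\ref{balance}). By the Cauchy--Schwarz inequality and $\nu(y^2)\le C$, we obtain for every non-random $b$
\[
\big|\nu\big(\tr[\rho(b)\rho({\cal G}b)]\big)\big|\le C(\alpha+\epsilon)\|b\|^2 .
\]
For $b=e^{s{\cal G}}a$ the left side is $\frac12|\frac d{ds}\nu(q_b)|$. Integrating over $s\ge0$ gives
\begin{equation}
\nu(q_a)\le C(\alpha+\epsilon)\|a\|^2\qquad\mbox{whenever }\varpi(a)=0 .
\label{mixing}
\end{equation}

Take $a:=h_\le-\varpi(h_\le)$, so that $\|a\|\le M$ and
\[
\rho(h)-y_*1=\rho(a)+\rho(h_>)-\varpi(h_>)1 .
\]
By (\ref{mass}) for $\mu^*$ we have $\varpi(h_>)\le2\eta(M)/\mu^*(v)\le C\eta(M)$. With (\ref{mixing}) and Lemma \ref{tail} this gives
\[
\nu\big(\|\rho(h)-y_*1\|_2^2\big)\le CM^2(\alpha+\epsilon)+C\eta(M).
\]
The claim follows from Proposition \ref{comparison} and Lemma \ref{parameters}.
\end{proof}

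\section{Proof of Theorems}

\subsection{Proof of Theorem \ref{main}}

By (\ref{ystar}) and Lemma \ref{parameters}, $y_*^2\to1/\vv(E)$. By Proposition \ref{weights},
$\nu(y^2)=j^2y_*^2+o(1)$ and $\nu(q_h)=jy_*^2+o(1)$.
Since $N\zeta\to0$, equation (\ref{stationary}) and Lemma \ref{reduced} give
\[
\frac N{\lambda^2}(\gamma_1+\dots+\gamma_j)=\frac12\nu(y^2+q_h)+o(1)
\longrightarrow\frac{j(j+1)}{2\,\vv(E)} .
\]
Subtract the same statement for $j-1$ and use $W/N\to1$. \qed

\subsection{Proof of Theorem \ref{Thouless}}

The function $n_\Lambda$ is the convolution of the integrable function $\pi^{-1}(4-E^2)^{-1/2}1(|E|<2)$ with the empirical law of the $e_k$. These laws converge weakly, so $n_\Lambda\to n$ in $L^1({\bf R})$. Also $0<n(E)<\infty$ for a.e.\ $E\in(-2d,2d)$.

By Lemma \ref{divisors} below, $\omega\ge(\delta_\Lambda/W)^{C_1}$ outside a set of energies of measure $O(1/W)$. Take $C_0:=7C_1+6$. Then $\lambda W^5\omega^{-7}\le1/W$ outside that set, for large $W$. By the Borel--Cantelli lemma, every subsequence has a further subsequence along which the hypotheses of Theorem \ref{main} hold for a.e.\ $E\in(-2d,2d)$. This implies convergence in measure. \qed

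\section{Appendix I}

This appendix contains the proof of Proposition \ref{reduction}. Other ways of eliminating the closed channels can be found in \cite{SB,SV}. We quote two results.
\begin{itemize}
\item[(G)] Suppose that a set ${\cal S}$ of real symmetric $W\times W$ matrices has no non-trivial common invariant subspace and contains two matrices whose difference has rank one. Then for every $E\in{\bf R}$ the matrices $\left(\begin{smallmatrix}E-X&-1\\1&0\end{smallmatrix}\right)$, $X\in{\cal S}$, generate a Zariski dense subgroup of ${\rm Sp}(2W,{\bf R})$ (\cite{G}; see also \cite[Section 3.2]{MS}).
\item[(F)] Let $T_n$ be bounded i.i.d.\ symplectic matrices whose support generates a Zariski dense subgroup. For every isotropic subspace $F$, the quantity $n^{-1}\EE\log\vol(T_n\cdots T_1|F)$ converges to the sum of the $\dim F$ largest Lyapunov exponents. This is Furstenberg's theorem in the irreducible representation spanned by the isotropic multivectors \cite[Part A, Chapters III and IV]{BL}.
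\end{itemize}
The support of $\triangle_\Lambda+\lambda V_n$ satisfies the hypothesis of (G). Indeed, its differences include a non-zero multiple of each coordinate projection, and $\Lambda$ is connected.

\medskip\noindent{\it Step 1: coordinates.}
Write $T_n=T^0(1+\lambda J_n)$, where $T^0$ is the free transfer matrix and $J_n(\psi,\psi'):=(0,V_n\psi)$. In a closed channel, $T^0$ has real eigenvalues $\varrho_k^{\pm1}$, $|\varrho_k|>1$, with eigenvectors $(\varrho_k^{\pm1},1)$. From $|E-e_k|\ge2+\omega$ we get
\[
|\varrho_k|\le C,\qquad|\varrho_k|^{-1}\le1-c\,\omega,\qquad|\varrho_k-\varrho_k^{-1}|\ge2\sqrt\omega .
\]
Decompose ${\bf R}^{2W}=X^u\oplus X^c\oplus X^s$ into the expanding directions, the open channels and the contracting directions. Identify $X^c$ with ${\bf C}^p$ by (\ref{z}). We use the Euclidean norm for which this decomposition is orthogonal, the above eigenvectors are orthonormal, and the norm on $X^c$ is $|z|$. In this norm $\|J_n\|\le C/\omega$. We denote blocks by superscripts. A direct computation from (\ref{z}) gives $J_n^{cc}z=iU_n(z+\bar z)$, that is, $J_n^{cc}=\Xi_n$.

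\medskip\noindent{\it Step 2: an invariant set.}
Let ${\cal N}$ be the set of isotropic subspaces ${\cal U}$ with the following two properties:
\begin{itemize}
\item ${\cal U}$ is the graph of a map $K:X^u\to X^c\oplus X^s$ with $\|K\|\le C_2\tau$;
\item its symplectic complement ${\cal U}'$ is the graph of a map $G:X^u\oplus X^c\to X^s$ with $\|G\|\le C_2\tau$.
\end{itemize}
This set is compact and contains $X^u$. If $\|K\|\le1$, then $T_n$ maps the graph of $K$ to the graph of a map of norm at most $(1-c\,\omega)(\|K\|+C\lambda/\omega)$. The same holds for $G$. So $T_n{\cal N}\subset{\cal N}$, provided that $C_2$ is large and $\tau$ is small.

For ${\cal U}\in{\cal N}$ define $\iota_{\cal U}:X^c\to{\cal U}'/{\cal U}$ by $z\mapsto[z+Gz]$. Its inverse is $[\psi]\mapsto\psi^c-K^c\psi^u$, and both maps are uniformly bounded. The map $\iota_{\cal U}$ is symplectic, because $X^s$ is isotropic and symplectically orthogonal to $X^c$. Consider the Markov chain on ${\cal N}\times{\cal M}$ given by
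\[
{\cal U}_n=T_n{\cal U}_{n-1},\qquad\Theta_n=g_n\Theta_{n-1},\qquad
g_n:=\iota_{{\cal U}_n}^{-1}\,T_n\,\iota_{{\cal U}_{n-1}} .
\]
It is a Feller chain on a compact space, so it has a two-sided stationary version. Let ${\cal F}_n$ be generated by the chain and the potential up to time $n$.

\medskip\noindent{\it Step 3: expansion of $g_n$.}
Let $|z|=1$, $J:=J_n$ and $\psi:=T_n(z+G_{n-1}z)$. Then
\begin{gather*}
\psi^c=D_\kappa(1+\lambda J^{cc}+\lambda J^{cs}G_{n-1})z,\qquad
\psi^u=T^0\big(\lambda J^{uc}z+O(\tau^2)\big),\\
K_n^cT^0=D_\kappa(K_{n-1}^c+\lambda J^{cu})+O(\tau^2)\quad\mbox{on }X^u .
\end{gather*}
Since $g_nz=\psi^c-K_n^c\psi^u$, it follows that
\[
D_\kappa^{-1}g_n=1+\lambda J^{cc}+\lambda\big(J^{cs}G_{n-1}-K^c_{n-1}J^{uc}\big)-\lambda^2J^{cu}J^{uc}+O(\tau^3).
\]
This map is symplectic and close to $1$. Its logarithm $Z_n$ therefore lies in ${\mathfrak g}$, and $Z_n=\lambda\Xi_n+O(\tau^2)$. As $J_n$ is centered and independent of ${\cal F}_{n-1}$,
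\[
\EE[Z_n|{\cal F}_{n-1}]=\lambda^2Q+O(\tau^3),\qquad
Q:=-\EE\big[J^{cu}J^{uc}+\tfrac12(J^{cc})^2\big].
\]
The map $Q$ does not depend on $\lambda$. Letting $\lambda\to0$ at fixed $\Lambda$ shows that $Q\in{\mathfrak g}$.

\medskip\noindent{\it Step 4: the exponents.}
Let $\Theta_0=(L,F)$, and let $\hat L,\hat F\subset{\cal U}_0'$ be the preimages of $\iota_{{\cal U}_0}L$ and $\iota_{{\cal U}_0}F$. They are isotropic, ${\cal F}_0$-measurable, and have dimensions $W$ and $W-j$. With $\Phi_n:=T_n\cdots T_1$, the difference
\[
\log\vol(\Phi_n|\hat L)-\log\vol(\Phi_n|{\cal U}_0)-\log\vol(g_n\cdots g_1|L)
\]
is bounded in $n$, and likewise for $F$. By (\ref{w}) and stationarity,
\[
\EE[w(\Theta_1)-w(\Theta_0)]=\lim_{n\to\infty}\frac1n\EE\big[\log\vol(\Phi_n|\hat L)-\log\vol(\Phi_n|\hat F)\big].
\]
Condition on ${\cal F}_0$ and apply (F) and bounded convergence. The limit is $\gamma_1+\dots+\gamma_j$. \qed

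\section{Appendix II}

Here we estimate the small divisors. Constants depend only on $d$.

\begin{lemma}\label{divisors}
There is a constant $C_1$ such that, if $0<\delta_\Lambda\le1$, the set of $E\in[-2d,2d]$ with $\omega(\Lambda,E)<(\delta_\Lambda/W)^{C_1}$ has measure at most $C/W$.
\end{lemma}

\begin{proof}
Let $m_1,\dots,m_r$ be non-zero integers with $\sum|m_i|\le4$. There are finitely many such patterns. The expression
\[
P:=\prod_{s\in\{\pm1\}^r}\Big(1-\prod_{i=1}^rz_i^{s_im_i}\Big),\qquad z_i+z_i^{-1}=E-x_i ,
\]
is invariant under each substitution $z_i\mapsto1/z_i$. So it is a real polynomial in $E,x_1,\dots,x_r$.

If the $x_i$ are real and distinct, then $P$ is not identically zero in $E$. To see this, take $E>2+\max x_i$ and $z_i>1$. The derivative of $\sum s_im_i\log z_i$ is $\sum s_im_i((E-x_i)^2-4)^{-1/2}$, which is unbounded as $E\downarrow2+\max x_i$. So each factor of $P$ is a non-zero analytic function on this half-line.

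By the \L ojasiewicz inequality, the largest coefficient of $P$ as a polynomial in $E$ has modulus at least $c\prod_{i<i'}|x_i-x_{i'}|^C$ for $x\in[-2d,2d]^r$. Take the $x_i$ to be distinct eigenvalues $e_{k_i}$. Where these channels are open, $|P|\le2^{15}|1-e^{i\sum m_i\kappa_{k_i}}|$. By the Remez inequality, this divisor is smaller than $\delta\in(0,1)$ only on a set of measure at most $C(\delta\,\delta_\Lambda^{-C})^{1/C}$. There are $O(W^4)$ choices of channels, and the thresholds exclude a set of measure at most $4W\delta$. It remains to put $\delta=(\delta_\Lambda/W)^{C_1}$ with $C_1$ large.
\end{proof}

Finally we check that $\delta_\Lambda>0$ when the $p_i:=\ell_i+1$ are distinct primes $\ge7$. Suppose $e_k=e_l$. The number $x_i:=2\cos(\pi k_i/p_i)-2\cos(\pi l_i/p_i)$ lies in the $p_i$-th cyclotomic field. Since $\sum x_i=0$, it also lies in the compositum of the other fields, so it is rational. The numbers $2\cos(2\pi m/p_i)$, $1\le m\le(p_i-1)/2$, are linearly independent over ${\bf Q}$ and sum to $-1$. There are at least three of them, and $x_i$ is a combination of at most two. Hence $x_i=0$ for all $i$, and $k=l$.

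\end{document}
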